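\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill$\Box$\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newcommand{\C}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\XX}{\mathfrak X}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cM}{\check M}
\newcommand{\cH}{\check H}
\newcommand{\cJ}{\check J}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Langlands duality and singular Hitchin fibres}
\author{Claude}
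\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the duality between the smooth Hitchin fibres of a complex simple group and of its Langlands dual extends over the whole base, including the nilpotent cone. The Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf on the stacks of semistable Higgs bundles, and this defines the equivalence of quasi-BPS categories conjectured by P\u adurariu and Toda. For $G_2$ it lifts Hitchin's involution of the base to an autoequivalence.
\end{abstract}

\section{Introduction}

Kapustin and Witten \cite{KW} interpret the geometric Langlands programme as a mirror symmetry between the moduli spaces of Higgs bundles for a group $G$ and for its dual ${}^LG$. The two spaces fibre over the same base, and the first sign of the symmetry is that their smooth fibres are dual abelian varieties. Hausel and Thaddeus \cite{HT} found this in type $A$, Donagi and Pantev \cite{DP} proved it in general, and Hitchin \cite{H} worked it out with spectral curves for $Sp(2m)$, $SO(2m+1)$ and $G_2$. For $G_2$ there is only one moduli space, and dual fibres are exchanged by
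\begin{equation}\label{inv}
(f,q)\mapsto (f,f^3/54-q).
\end{equation}

Dual abelian varieties have equivalent derived categories, and it has been expected since \cite{DP} that the equivalence continues across the singular fibres. The known results are almost all in type $A$. Arinkin \cite{A} treated integral spectral curves, and this was extended to fine compactified Jacobians in \cite{MRV} and to Prym varieties in \cite{FHR}, \cite{GS}. Toda \cite{T1}, \cite{T2} has recently included strictly semistable Higgs bundles, over a locus of reduced spectral curves. For general groups there is the partial transform of Arinkin and Fedorov \cite{AF}, for integral fibres.

Over the whole base one must first say which sheaves are to be used, for the moduli stack is singular and has nonabelian stabilizers. P\u adurariu and Toda \cite{PT} define, by a bound on the weights of these stabilizers, a {\it quasi-BPS category} $\TT_G(d)_w$ of complexes on the stack of semistable Higgs bundles of topological type $d$, with central character $w$. Their Conjecture 1.5, a categorical form of the mirror symmetry of \cite{HT}, is that
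$$\TT_{{}^LG}(w)_{-d}\simeq \TT_G(d)_w .$$
We prove this for every simple group and all $d,w$, in genus $g>1$ (in rank one we need $g>2$). They deduce the conjecture from a larger one involving unstable Higgs bundles, which we do not prove here.

Arinkin's idea was that the kernel should be the Cohen--Macaulay extension of the Poincar\'e bundle. His construction uses the Hilbert scheme of the plane, and for a general group we need a substitute. We add flags at some points of the curve, which gives a smooth moduli space, and reduce modulo a large prime $p$. Differential operators then form an Azumaya algebra \cite{BMR}, \cite{BB}, and, as in Kaledin's construction of tilting bundles \cite{Ka}, splitting it produces vector bundles. We identify these with Fourier--Mukai transforms of very ample bundles, and so obtain control of the kernel at the nilpotent cone. In the second half of the paper we remove the flags by restricting to Higgs fields with zero residue, a device used for cohomology in \cite{HMMS}. The weight bound of \cite{PT} turns out to be exactly the one satisfied by the splitting bundle.

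\section{Semistable Higgs bundles}

\subsection{The Hitchin fibration}

Let $\Sigma$ be a compact Riemann surface of genus $g>1$ with canonical bundle $K$. Let $G$ be a complex simple group, with finite centre $Z$, maximal torus $T$ and Weyl group $W$. If $G$ has rank one we assume $g>2$.

Let $X$ and $Y$ be the stacks of semistable Higgs bundles for $G$ and ${}^LG$. An invariant form identifies their Hitchin bases with a single space $B$, and both stacks are local complete intersections, flat over $B$ \cite{BD}, \cite{F}. The components $X_d$ are labelled by $d\in\pi_1(G)$, and sheaves on $X$ decompose according to the characters $w$ of $Z$. For $Y$ the two sets change places.

A point of $B$ is {\it elliptic} if it does not come from a proper Levi subgroup. Over such points every Higgs bundle is stable and has finite automorphism group. A maximal parabolic subgroup with unipotent radical of dimension $u$ contributes a locus of codimension $(2g-2)u-1$, so the non-elliptic points have codimension at least two.

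Functors on complexes are derived, $D^b$ is the dg category of bounded coherent complexes, and $E^\vee=R\mathcal Hom(E,\OO)$. The {\it extension} of a sheaf from an open set means its underived direct image.

\subsection{Weights}

Let $x$ be a Higgs bundle and $\lambda:\Gm\to{\rm Aut}(x)$ a homomorphism. It gives a cocharacter of $G$ up to conjugacy, and we put $|\lambda|=\sum_{\alpha>0}|\langle\alpha,\lambda\rangle|$. By Riemann--Roch, the positive weights of the cotangent complex of $X$ add up to $(2g-2)|\lambda|$.

Suppose a stack is embedded by $\iota$ in a smooth stack, as the zero locus of a regular section of a bundle $V$. Let $v_-$ and $v_+$ be the sums of the negative and of the positive weights of $V_x^*$. We say that a complex $E$ {\it has weights in} an interval $I$ at $(x,\lambda)$ if the weights of the derived fibre of $\iota_*E$ lie in $I+[v_-,v_+]$. Enlarging the presentation tensors this fibre with an exterior algebra, so the condition does not depend on $\iota$. If $E$ is perfect it says that the weights of $E_x$ lie in $I$.

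The quasi-BPS category $\TT(X)\subset D^b(X)$ of \cite{PT} consists of the complexes which have weights in
$$[-(g-1)|\lambda|,\ (g-1)|\lambda|]$$
at every $(x,\lambda)$. Over the elliptic locus this is no condition.

\begin{thm}\label{main}
There is a maximal Cohen--Macaulay sheaf $\PP$ on $X\times_BY$, which restricts to a Poincar\'e bundle wherever the cameral curve is smooth, such that
$$\Psi(E)=\pr_{X*}R\mathcal Hom_{X\times Y}(\pr_Y^*E^\vee,\PP)$$
defines, for all $d$ and $w$, a $B$-linear equivalence $\TT(Y_w)_{-d}\simeq\TT(X_d)_w$.
\end{thm}

For perfect $E$ this is the usual transform $\pr_{X*}(\PP\otimes\pr_Y^*E)$.

\begin{ex}
For $Sp(2m)$, the sheaves on which $-1$ acts trivially correspond to the spin component for $SO(2m+1)$, and those on which it acts by $-1$ to the other component. For $G_2$, $F_4$ and $E_8$ we have $Y=X$ and $\Psi$ is an autoequivalence. For $G_2$ it covers (\ref{inv}), and so it acts on the complexes supported on the nilpotent cone.
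\end{ex}

\section{Parabolic Higgs bundles}

\subsection{The moduli space}\label{par}

Choose distinct points $D=x_1+\dots+x_n$, with $n$ even and large. The stack $X_D$ of semistable Higgs bundles with values in $K(D)$ is smooth, and has a good moduli space, projective over its base $B_D$ \cite{F}, \cite{FH}. Let $\hat X_D\to X_D$ be the bundle of flags at the points $x_i$. Its fibre $\FF$ is a product of $n$ flag manifolds. Let $\XX\subset\hat X_D$ be the locus where each residue lies in the chosen Borel subalgebra. It maps to the affine space
$$A=B_D\times_{(\mathfrak t/W)^n}\mathfrak t^n,$$
on which scaling the Higgs field acts with positive weights. For large $n$ the non-elliptic points of $A$ have codimension at least four. The Higgs fields without poles give
$$X\stackrel{\varpi}{\longleftarrow}\hat X\stackrel{i}{\longrightarrow}\XX,$$
where $\varpi$ is the whole flag bundle.

A character $\mu$ of $T^n$ gives a line bundle $\OO(\mu)$, nef on $\FF$ if $\mu$ is dominant. The relative canonical bundle of $\hat X_D$ has a square root $\OO(-\rho)$ with trivial central character: a path from $x_i$ to $x_j$ identifies the obstructions at these points, and they cancel in pairs.

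We shall use the following chart. Level structures on a large divisor containing $D$ present an open set of $G$-bundles, containing all those which occur, as $L/\GG$. Here $L$ is smooth and $\GG$ is the group of points of $G$ on that divisor. Its Lie algebra $\mathfrak k$ is perfect, and we put $r=\dim\mathfrak k$. Let $\tilde{\mathfrak g}$ be the Grothendieck--Springer space, and
$$U=T^*L\times\tilde{\mathfrak g}^n .$$
Then $\XX$ is open in $U_0/\GG$, where $U_0$ is the zero set of the moment map. The parabolic nilpotent cone is isotropic \cite{BKV}. It follows by scaling that $U_0$ has codimension $r$, and that $\XX$ is flat over $A$ with fibres of dimension $e=\dim B+\dim\FF$.

Take a rational character $\theta$ of $T^n$ on a generic ray close to that of $(\rho,\dots,\rho)$, and let $M\subset\XX$ be its semistable locus, relative to the moduli space of $X_D$. Only finitely many tori occur as maximal tori of stabilizers, and $\theta$ is nonzero on each nontrivial one. So $M$ has finite stabilizers, which embed in $T$. It is therefore a smooth Deligne--Mumford stack, with trivial canonical bundle and with coarse space projective over $A$. By Koll\'ar's theorem \cite{Ko}, $H^2(M,\OO)$ is a torsion-free $\OO(A)$-module. We write $M_0$ for the scheme-theoretic fibre over $0$.

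Every point of $X$ has a choice of flags which lies in $M$. Indeed, its invariant parabolic reductions of degree zero form a family whose dimension is bounded independently of $n$. For general flags, each reduction is thus in general position at all but a bounded number of the $x_i$, and its Hilbert--Mumford weight is positive when $n$ is large.

We define $\cM$ in the same way for ${}^LG$, transferring $\theta$ by a rational invariant form. The two spaces depend only on the ray, and we shall take $\theta$ small. Every statement below has a counterpart with the groups interchanged.

\subsection{Smooth fibres}

Use a Kostant section as origin. Over the smooth cameral curves, $M$ and $\cM$ are then dual Picard stacks: this is the theorem of \cite{DP}, proved for any positive twist in \cite{CZ}. Let $P$ be the Poincar\'e bundle. It pairs the components on each side with the central characters on the other. We write $\Phi$ for the transform from $\cM$ to $M$ with kernel $P$, and $\Phi'$ for the one with kernel $P'=P^{-1}$.

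On the cameral curve a Higgs bundle has a canonical Borel reduction, and so gives a $T$-bundle. Up to torsion and rational multiples, $P$ is the Deligne pairing of the $T$-bundle with the ${}^LT$-bundle \cite{CZ}. By Riemann--Roch, the determinant line bundle is likewise the self-pairing of the $T$-bundle under the Killing form. The bundles $\OO(\mu)$ are evaluations of the $T$-bundle at points, so they are numerically trivial on the fibres.

Normalize the two determinant polarizations, by the invariant form and its inverse, so that they are dual. Write $(k,\mu)$ for $k$ times the polarization plus $\OO(\mu)$, and call $c_1/\rk$ the {\it slope} of a bundle. Mukai's transform acts on the slopes of semi-homogeneous bundles by the Legendre transformation \cite{M}. Choosing the sign of $P$ suitably, this reads
\begin{equation}\label{slope}
\Phi:(k,\mu)\mapsto(-1/k,\ \mu/k),\qquad \Phi':(k,\mu)\mapsto(-1/k,\ -\mu/k),
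\end{equation}
and the same formulas hold from $M$ to $\cM$. For small $\theta$ the class $(1,\theta)$ is ample. Fix ample line bundles $H_1$ and $\cH_1$, pulled back from the coarse spaces, which are multiples of it.

\subsection{Nodal fibres}

For large $n$ we can prescribe low order jets of a point $a\in A$. Outside codimension two, $a$ therefore fails to be transverse to the discriminant at no more than one point of $\Sigma$, away from $D$. There it either passes in a general direction through a stratum of codimension two, or is simply tangent to the smooth part. The discriminant has valuation two in both cases, and the affine Springer fibre is discrete in the first and a union of infinite chains of rational curves in the second. Ng\^o's product formula and his calculation of components and automorphisms (\cite{N}, \S\S3.7, 4.10, 4.11, 4.15, 8.3) give the following description, over a $\C^*$-invariant open set $A^\circ$ whose complement has codimension at least two.

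All stabilizers equal $Z$. Taking one component and one central character at a time, and twisting by some $\OO(\mu)$, we may thus treat $M$ as a variety. Its fibres $M_a$ are integral, and a smooth group scheme $J$ with connected fibres acts on them. Either $J_a$ is an abelian variety and $M_a$ is a torsor, or $J_a$ is an extension of an abelian variety by $\Gm$ and there are two orbits. One is the free orbit of {\it regular} points, and the other is an abelian variety of dimension $e-1$.

Since the fibres are integral, vertical divisors are principal. So $P$ and $P'$ have unique reflexive extensions to $\XX\times_A\cM$, and similarly with the groups interchanged. We keep the same names for them. They are invariant under scaling, and invertible where the fibre product is smooth. For $x\in J$, $y\in\cJ$ and a line bundle $H$ on $M$ we have
\begin{equation}\label{trans}
t_x^*P\cong P\otimes P_x,\qquad t_y^*P\cong P\otimes P_y,\qquad t_x^*H\cong H\otimes P_{\phi_H(x)},
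\end{equation}
where $\phi_H:J\to\cJ$ is a homomorphism, and an isogeny if $H$ is ample. Two consequences will be used.

{\it (A) If a sheaf on $\cM_a$ is invariant under tensoring with all $P_x$, its support contains no complete curve lying in an orbit.} For on the normalization of such a curve, determinants would show that a fixed power of every $P_x$ is trivial. This is false for the bundles $t_y^*\cH_1\otimes\cH_1^{-1}$, with $y$ moving in the abelian variety generated by the curve.

{\it (B) $P_y$ is trivial on $M_a$ for only finitely many $y\in\cJ_a$.} Otherwise the stabilizer of $H_1$ in $J_a$, which is affine, would contain $\Gm$. Both ends of a $\Gm$-orbit lie in the connected fixed locus, so $H_1$ would have degree zero on its closure.

\begin{prp}\label{nodal}
After a subset of codimension two is removed from $A^\circ$, the sheaf $P$ over $A^\circ$ is flat over both factors, is Cohen--Macaulay with dual $P'$, and defines an equivalence.
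\end{prp}

\begin{prf}
The non-regular points of $\cM$ have codimension two. At the generic point of this locus, two local parameters form a regular sequence on the reflexive sheaf $P$, so $P$ is flat there. By (\ref{trans}) the non-flat locus is a union of orbits, so its image in $A^\circ$ has codimension at least two.

We now argue as in \cite{BM}. The kernel $\mathcal C$ of the composition of $\Phi$ with its right adjoint has derived fibres $\RHom_M(P_y,P_{y'})$, in degrees $0$ to $\dim M$. For fixed $y$, (A) applies to its cohomology sheaves. Their support meets the closed orbit in a finite set, and then has dimension at most one, since a surface would contain a curve avoiding that set. Hence the support of $\mathcal C$ has codimension at least $\dim M$ in $\cM\times\cM$. By the acyclicity lemma $\mathcal C$ is a shifted Cohen--Macaulay sheaf of exactly this codimension, and $\Hom(P_y,P_{y'})\ne0$ on its support.

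A component other than the diagonal would give, for a general regular $y$ in a nodal fibre, a curve of regular $y'$ with $P_y\cong P_{y'}$, contrary to (B). So $\mathcal C$ is a line bundle on the diagonal. It is an algebra, so its unit is invertible and $\Phi$ is fully faithful. The same holds for the transposed functor, and hence $\Phi$ is an equivalence.

Suppose that some $P_y$ had torsion. The restriction of $P_y$ to the closed orbit, and the subsheaf killed by the ideal of that orbit, are nonzero homogeneous bundles. They have respectively a quotient and a subbundle in $\Pic^0$. For suitable $z\in\cJ_a$ this gives a nonzero map $P_y\to P_y\otimes P_z=P_{y+z}$ with torsion image, contradicting full faithfulness. So $P_y$ is torsion-free. Its non-Cohen--Macaulay locus is invariant and of codimension at least two, hence empty.
\end{prf}

Call a vector bundle on $M_a$, with trivial central character, {\it homogeneous} if its transform has finite support. This condition is open in families. The transform has amplitude $[0,e]$, so it is then a sheaf in degree $e$, and the bundle is an iterated extension of torsion-free sheaves $P'_y$ of rank one. A homogeneous bundle is therefore Gieseker semistable for every polarization, with the reduced Hilbert polynomial of $\OO$. Applying (A) to the closed orbit we obtain:

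\begin{prp}\label{hom}
Let $a\in A^\circ$ and let $V$ be a $J_a$-invariant vector bundle on $M_a$. If $H^*(V\otimes P_y)=0$ for all but finitely many $y\in\cJ_a$, then $V$ is homogeneous.
\end{prp}

\section{Differential operators}

\subsection{The splitting}

All of the above is defined over a finitely generated ring. After localizing the ring, it remains true at its closed points, which occur in all large characteristics $p$. Extension of a given sheaf from $A^\circ$ also commutes with reduction, because a regular sequence of length two in the ideal of the complement stays regular. In this section we work over an algebraically closed field of such a characteristic. We regard each space as the Frobenius twist of a conjugate space, and write $F$ for the Frobenius map from the latter. We use the same name for corresponding line bundles, so that $F^*N=N^p$.

Over $L\times\FF$ there is the tautological $T^n$-bundle. Take the sheaf of $T^n$-invariant crystalline differential operators on it, and conjugate by $\kappa^{(p+1)/2}$, where $\kappa$ is the canonical bundle. Call the result $\DD$. By \cite{BMR} it is an Azumaya algebra on the \'etale cover of $U$ obtained by setting $c^p-c$ equal to the eigenvalues of the residues. Conjugation by a $p$th power is trivial, so transposition gives $\DD^{op}\cong\sigma^*\DD$, where $\sigma$ changes the sign of the Higgs field and of $c$.

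The quantum moment map $\mathfrak k\to\DD$ is a restricted homomorphism on $U_0$. So the equivariant splittings of $\DD$ on which $\mathfrak k$ acts by this map form a $\Gm$-gerbe over $U_0/\GG$ \cite{BB}. Let $S$ be the spectrum of the completed local ring of $A$ at $0$. Over $S$ we always use the root $c$ which vanishes at $0$.

\begin{prp}
After an extension of the ground field, $\DD$ has an equivariant splitting $\mathcal E$ over $\XX_S$.
\end{prp}

\begin{prf}
A trivialization of the gerbe is a twisted line bundle, and on a regular stack it extends from any dense open set. It also extends from $M_S$ to $\XX_S$, since the complement has codimension at least four in a local complete intersection (\cite{SGA}, XI.3.13).

Consider first a geometric generic fibre $M_a$. The total space of the $T^n$-bundle over it is open in a vector bundle, so it suffices to trivialize the gerbe there. Each component of this space is a semi-abelian variety. It maps generically \'etale to the moduli of bundles with unipotent level structure, because a general cotangent fibre meets the nilpotent cone only in zero. The gerbe is then generically that of connections whose $p$-curvature is the restriction of the Liouville form \cite{BB}. This form is $T^n$-invariant, and hence translation invariant. On invariant forms, the $p$-curvature of $d+\omega$ is the sum of a bijective $p$-linear map and a linear map, so it is surjective. The gerbe is thus trivial on $M_a$.

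Now pull the gerbe back to $M$, over power series in $s$, by multiplying the Higgs field by $s$. At $s=0$ we are on the zero section, where $F_*\kappa^{(p+1)/2}$ is a splitting. The obstructions to continuing it order by order lie in $H^2(M,\OO)$. This is torsion-free, so they can be tested on $M_a$. There the gerbe is trivial over a finite extension of the field of Laurent series, and so over its valuation ring. Since line bundles on an abelian variety are unobstructed, the obstructions vanish. Grothendieck's existence theorem gives a splitting over $\OO(A)[[s]]$. Enlarge the ground field to contain the Laurent series in $s$, and undo the scaling.
\end{prf}

\subsection{The bundles $E_N$}

Let $N$ be a product of a power of the determinant bundle and some $\OO(\mu)$. The symbols of the moment map form a regular sequence, so $\DD\otimes N\otimes\Lambda^\bullet\mathfrak k$ resolves the coinvariants $(\DD\otimes N)_{\mathfrak k}$. These are therefore a maximal Cohen--Macaulay sheaf on $U_0$. Over $S$, define $V_N$ and $E_N$ by
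$$(\DD\otimes N)|_{U_0}=\mathcal E\otimes V_N,\qquad (\DD\otimes N)_{\mathfrak k}=\mathcal E\otimes E_N .$$
Then $E_N$ is a maximal Cohen--Macaulay sheaf on $\XX_S$, and a vector bundle of rank $p^e$ on $M_S$. If $\iota$ is the inclusion of $U_0$ in $U$, then
\begin{equation}\label{koszul}
\iota^*\iota_*E_N=V_N\otimes\Lambda^\bullet\mathfrak k,
\end{equation}
a complex in degrees $[-r,0]$. On the right it is the conjugate of $\GG$ which acts, so weights there must be divided by $p$.

The filtration by order deforms $\Hom(V_N,V_{N'})$ and $\Hom(E_N,E_{N'})$ to Frobenius direct images; for the second this is Hamiltonian reduction by the Frobenius kernel \cite{BFG}. More precisely, there is a vector bundle on $M\times\mathbf A^1$, equivariant for scaling, which is $F_*(N^{-1}N')$ at $\hbar=0$. At $\hbar=1$ it splits over $S$ according to the roots $c$, and our summand is $\Hom(E_N,E_{N'})$. On the central fibre we may instead impose $c=0$ throughout. The family then consists of this summand alone, and $F$ is the Frobenius map of the symplectic leaf with nilpotent residues.

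Write $\equiv$ between line bundles, or slopes in $\Pic[1/p]$, which have the same degree on each complete curve in the central fibre and the same character on each diagonalizable group of automorphisms there. As part of the scaling action, $\sigma$ preserves these invariants. By transposition $V_\OO^*\cong\sigma^*V_\OO\otimes\Lambda$ for a line bundle $\Lambda$. Let $V_\OO$ have determinant $\delta$ and rank $2j+1$, so that $\delta^2\Lambda^{2j+1}\equiv\OO$. Change the splitting so as to tensor $V_\OO$ by $\delta^{-1}\Lambda^{-j}$. We then have
\begin{equation}\label{norm}
\Lambda\equiv\delta\equiv\OO .
\end{equation}
The slopes of $F_*N$ and $F_*\OO$ differ by $N/p$, so the deformation shows that $V_N$ has slope $\equiv N/p$.

\begin{prp}\label{EN}
The bundles $E_N$ on $M_S$ have the following properties.
\begin{enumerate}
\item The central character of $E_N$ is that of $N/p$. The slope of $E_\OO$ is numerically trivial, and ${\rm slope}(E_N)\equiv{\rm slope}(E_\OO)+N/p$.
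\item $\End E_N$ is homogeneous on the fibre over each point of codimension at most one in $S$.
\item If $NN'^{-1}$ is ample, then $\Hom(E_N,E_{N'})$ has cohomology on $M_0$ only in degree $e$.
\item If $p$ is large and congruent to $1$ modulo the orders of the stabilizers, then at each $x\in M_0$ the fibre of $E_N$ contains every character of ${\rm Aut}(x)$ with the right restriction to $Z$.
\end{enumerate}
\end{prp}

\begin{prf}
The Koszul resolution is self-dual, so $E_\OO^*$ is $\sigma^*E_\OO$ twisted by a line bundle $\equiv\Lambda$. With (\ref{norm}) and the deformation, this gives 1.

For $a\in A^\circ$, the restriction of $F_*\OO$ to $M_a$ is translation invariant. Its twist by $P_y$ has no cohomology unless $py=0$, so it is homogeneous by Proposition \ref{hom}. The locus in $A^\circ\times\mathbf A^1$ where the deformation is not homogeneous is thus closed, invariant and disjoint from $\hbar=0$. It contains no divisor, since a weighted homogeneous equation for one would have zeros in $A^\circ\times\{0\}$. This gives 2.

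Statement 3 holds for $F_*(N^{-1}N')$ by Kodaira vanishing, duality and base change. It holds for $\hbar\neq0$ by semicontinuity and scaling.

For 4, the deformation computes the Brauer character of $\End E_N$ at $\gamma\in{\rm Aut}(x)$. It is $p^f$, where $f$ is the dimension of the fixed space of $\gamma$ in the tangent space of the leaf. If $\gamma\notin Z$ then $f<2e$. The character of $E_N$ at $\gamma$ then has absolute value at most $p^{e-1/2}$, and the orthogonality relations give the result.
\end{prf}

\subsection{Comparison with the transform}

Let $H$ and $\cH$ be line bundles on $M$ and $\cM$ of slopes $(h,\nu)$ and $(k,\mu)$. Over $A^\circ$ define
$$H*\cH=\Phi(\cH\otimes\Phi^{-1}H).$$
Suppose $h\ne0$ and $hk\ne1$. By (\ref{slope}), on the generic fibre this is, up to a shift which we ignore, a simple semi-homogeneous bundle of rank $|1-hk|^e$ and slope $(h,\nu-h\mu)/(1-hk)$. From (\ref{trans}),
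\begin{equation}\label{star}
t_x^*(H*\cH)\cong(t_x^*H)*\cH,\qquad (H*\cH)\otimes P_y\cong(H\otimes P_{(1-hk)y})*\cH .
\end{equation}

Fix a finite set $\mathcal N$ of characters of $T^n$ which gives all characters of all stabilizers in $M$. For $\nu_0\in\mathcal N$ we consider two cases.
\begin{itemize}
\item[I.] $\cH$ is fixed and sufficiently ample, $H=H_1^m(\nu_0)$ and $p=hk-1$.
\item[II.] $H=H_1^{-j}(\nu_0)$ with $j$ fixed and large, $\cH=\cH_1^m$ and $p=1-hk$.
\end{itemize}
We take $m$ so divisible that $hk$ is a multiple of the orders of all stabilizers, and $h\mu$ is a character trivial on $Z$. By Dirichlet's theorem $p$ is prime for infinitely many such $m$. Put $N=H(-h\mu)^{-1}$ in case I and $N=H(-h\mu)$ in case II. Then $H*\cH$ has rank $p^e$, slope $N/p$ up to torsion, and the central character of $E_N$.

Numerically trivial line bundles on the fibres form a bounded family over the ring of definition \cite{Br}. So Serre's theorems apply uniformly to all such twists and all large $p$.

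\begin{prp}\label{compare}
In both cases, for large $p$, there is a numerically trivial line bundle $\tau$ on $M_S$ such that $E_N\cong(H\otimes\tau)*\cH$ outside codimension two in $S$. Up to $\equiv$, the bundle $\tau$ depends on $\nu_0$ only through its central character. The same holds with $E_{N^{-1}}^*$ in place of $E_N$.
\end{prp}

\begin{prf}
Write $E=E_N$. We use only parts 1 and 2 of Proposition \ref{EN}, which also hold for $E_{N^{-1}}^*$.

On the geometric generic fibre $\End E$ is homogeneous, so $E$ is slope semistable. Let $E'\subset E$ be a saturated stable subsheaf with the same ratio of degree to rank. Then $E'\otimes E^*$ is saturated and of degree zero in $\End E$, so it is a homogeneous bundle, and so is its quotient $\End E'$. By \cite{M}, Theorem 5.8, $E'$ is semi-homogeneous. By Theorem 7.11 there, simple semi-homogeneous bundles with the same numerical slope differ by an element of $\Pic^0$. Thus $E'$ is a twist of $H*\cH$, and comparing ranks gives $E'=E$.

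Since $*\,\cH$ is an equivalence, it follows that $E=(H\otimes\tau)*\cH$ on the generic fibre itself, for a line bundle $\tau$. This extends uniquely to $M_S$. By (\ref{star}), the slopes of $E$ and $H*\cH$ differ by $\pm\tau/p$, so $\tau$ is numerically trivial. Changing $\nu_0$ by a character trivial on $Z$ changes these two slopes by the same amount, which gives the second assertion.

Now work over a point $a$ of codimension one in $S$, and put $E''=(H\otimes\tau)*\cH$. This is a vector bundle, by Proposition \ref{nodal} and Serre vanishing. In case II we apply these to each transform in turn, and in case I first to the kernel of $*\,\cH$, which is a sheaf flat over the target. Multiplication by $p$ is surjective on $J_a$, so (\ref{star}) shows that $\End E''$ is translation invariant. It also shows that $H^*(\End E''\otimes P_y)=H^*(P_{\pm py})$. Hence $\End E''$ is homogeneous on $M_a$.

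Scale the generic isomorphism to a map $E\to E''$ which is nonzero on $M_a$, and let $I$ be its image there. On the generic fibre $[E]=p^e[\det E]^{1/p^e}$ in rational $K$-theory, since an isogeny pulls $E$ back to a sum of copies of one line bundle \cite{M}. Classes supported on the principal divisor $M_a$ restrict to zero on it. So in Euler characteristics on $M_a$ we may replace both $E$ and $E''$ by $p^eN^{1/p}$.

Now $I\otimes E^*$ is a quotient of $\End E$, and $I\otimes E''^*$ is a subsheaf of $\End E''$. They have the same Hilbert polynomial, so by semistability it is proportional to that of $\OO$. With the polarization $N^{-1}$, this is the polynomial identity
$$\chi(I\otimes N^{-u-1/p})=\rk(I)\,\chi(N^{-1})\,u^e .$$
Setting $u=-1/p$ gives $\chi(I)=\pm\rk(I)\chi(N^{-1})/p^e$. But $\chi(N^{-1})$ is a fixed multiple of $h^e$, and is prime to $p$. Hence $I$ has rank $p^e$. The determinant of $E\to E''$ therefore vanishes on no divisor, and the map is an isomorphism. Since $S$ is factorial, one scaling works for all $a$.
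\end{prf}

The proposition holds equally for $P'$, with $\mu$ replaced by $-\mu$.

\section{Duality for parabolic Higgs bundles}

\subsection{The equivalence}

We return to characteristic zero by the following test. Take a bounded coherent complex on the central fibre. For large $m$ and $p$, its cohomology sheaves commute with reduction, and have no higher cohomology after twisting by the $m$th power of an ample bundle and by vector bundles from a bounded family. If these bundles together contain all characters of the stabilizers, each nonzero cohomology sheaf acquires a section. The hypercohomology of the twists then tells us in which degrees, and with which weights, the complex is nonzero.

\begin{thm}\label{parab}
On $M\times_A\cM$ the sheaf $P$ is flat over both factors, and $P^\vee=P'$. The functor $\Phi:D^b(\cM)\to D^b(M)$ is an equivalence.
\end{thm}

\begin{prf}
Fix $\cH$ as in case I, and let $\mathcal K$ be the extension to $M\times_AM$ of the kernel of $*\,\cH$. By Proposition \ref{compare}, the direct image of $\mathcal K\otimes H\otimes\tau$ is the vector bundle $E_N$. Apply the test to the derived fibre of $\mathcal K$ at a point of $M_0$ in the target. It shows that $\mathcal K$ is flat over that point. By properness and scaling, $\mathcal K$ is flat over all of $M$.

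Near the Kostant section in the source, $M$ is identified with a smooth group stack over $A$. Pull $\mathcal K$ back by multiplication by a positive integer which, over $A^\circ$, factors through $\phi_{\cH}$. This map is \'etale. Over $A^\circ$, (\ref{trans}) identifies the result with the pull-back of $\Phi(\cH)$ from the target, twisted by a line bundle. The total space is smooth, so the line bundle and the identification extend. Flatness over the target now says that the extension of $\Phi(\cH)$ from $A^\circ$, which is the underived direct image of $P\otimes\cH$, is locally free. This holds for $\cH=\cH_1^j(\mu)$ with $\mu$ arbitrary and all large $j$, so $P$ is flat over $M$. In the same way $P$ and $P'$ are flat over both factors.

We now use case II. By flatness, the dual of $\pr_*(P\otimes H^{-1}\tau^{-1})$ is a vector bundle on $\cM_S$. It extends $\Phi^{-1}(H\otimes\tau)$, and on $\cM_0$ it lies in a bounded family. Let $V$ be its product with $\cH_1^m$. Then
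\begin{equation}\label{test}
\Phi(V)=E_N,
\end{equation}
since these are vector bundles which agree in codimension one. By Proposition \ref{EN}(4), every character of ${\rm Aut}(x)$ occurs in $P_x$, for each $x\in M_0$. By symmetry the same holds for $P_y$. Hence, if $j$ is large, the bundles $V$ for $\nu_0\in\mathcal N$ contain all characters of the stabilizers in $\cM_0$, and can be used in the test.

Similarly there are test bundles $V'$ with $\Phi'(V')=E^*_{N'^{-1}}$. The terms $\pm h\mu$ cancel in $NN'$, so $(NN')^{-1}$ is ample. Let $\mathcal C$, on $\cM\times_A\cM$, be the convolution of $P$ and $P'$ over $M$, and let $\mathcal C_0$ be its derived restriction to $0\in A$. Then
$$R\Gamma(\mathcal C_0\otimes(V\boxtimes V'))=R\Gamma(M_0,\Hom(E_{N'^{-1}},E_N)),$$
which lies in degree $e$ by Proposition \ref{EN}(3). By the test and scaling, $\mathcal C[e]$ is a sheaf flat over $A$. It is the structure sheaf of the diagonal over $A^\circ$, and therefore everywhere. The other convolution is treated in the same way. So $P'[e]$ is inverse to $P$, and it must equal the kernel $P^\vee[e]$ of the adjoint.
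\end{prf}

\subsection{Unstable flags}

We next study $P$ on the larger stack $\XX\times_A\cM$. Say that a complex on $\XX$ lies in the {\it window centred at $c\theta$} if at every $(x,\lambda)$ it has weights in
$$c\langle\theta,\lambda\rangle+[-(g-1+n/2)|\lambda|,\ (g-1+n/2)|\lambda|].$$
Let $\eta$ be the sum of the positive weights on the tangent space of $U$. By Riemann--Roch, the condition says that the weights of the derived fibre in $U$ are within $\eta/2$ of $c\langle\theta,\lambda\rangle$.

A simple root $\alpha$ at one of the $x_i$ defines a $\mathbf P^1$-bundle $\pi_\alpha$ from $\hat X_D$ to a partial flag bundle. An {\it $\alpha$-line} is a fibre which lies in $\XX$. If $C\subset U_0$ lifts an $\alpha$-line or a fibre $\FF$ of $\varpi$, write $P_C$ for the derived restriction of $\iota_*P$ to $C\times\cM$.

\begin{prp}\label{stack}
\begin{enumerate}
\item In the variable $\XX$, the sheaves $P$ and $P'$ lie in the windows centred at $\theta$ and $-\theta$.
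\item For each fibre $\FF$ of $\varpi$, the complex $R\Gamma(\FF,P_\FF(-\rho))$ on $\cM$ lies in degrees $[-r,0]$.
\item For each $\alpha$-line $\ell$, the complex $R\Gamma(\ell,P'_\ell)$ lies in degrees $[-r,0]$, and $R\Gamma(\ell,P'_\ell(-1))$ in degrees $[1-r,1]$.
\end{enumerate}
\end{prp}

\begin{prf}
Each assertion fails on a closed set, invariant under scaling. The image of this set in $A$ is closed, by semistable reduction; in 1 we apply this to the Levi subgroup centralizing $\lambda$. So we may work on the central fibre. Since $E_N$ is Cohen--Macaulay, (\ref{test}) holds on all of $\XX_S$. The test reduces us to the terms of (\ref{koszul}), and so to $V_N$. In case II the class $N/p$ tends to $(0,\theta)$ as $p$ increases, or to $(0,-\theta)$ if we use $P'$.

The fibre of $\End V_\OO$ has the weights of a fibre of $F_*\OO$, whose extremes are $\pm(p-1)\eta$. By (\ref{norm}) the weights of $V_\OO$ are symmetric, so their extremes are $\pm(p-1)\eta/2$. Those of $V_N$ are shifted by the weight of $N$, and those of $\Lambda^\bullet\mathfrak k$ are bounded. Divide by $p$ and let $p$ tend to infinity to obtain 1.

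A fibre $\FF$ is the zero section of $T^*\FF$, where differential operators are split by the Frobenius direct image of a line bundle \cite{BMR}. If $N$ restricts to $\OO(\xi)$, then $V_N$ restricts to a sum of copies of $F_*\OO(\xi-\rho)$, twisted by a line bundle. Since $V_N$ has slope $\xi/p$, that line bundle is $\OO(\rho)$. For large $p$ the weight $\xi-\rho$ is dominant. So $V_N(-\rho)$ has no higher cohomology, by Kempf's theorem, and 2 follows.

Near an $\alpha$-line, $\FF$ is a product with $\mathbf P^1$, and the line is the zero section of $T^*\mathbf P^1$ times a point. So $V_N|_\ell$ is a sum of copies of the Frobenius direct image of one line bundle, and involves only two adjacent degrees. For $P'$ its slope is strictly between $-1$ and $0$, because $\theta$ is small. These degrees are therefore $-1$ and $0$, which gives 3.
\end{prf}

The point of the weight bound is that unstable flags do not contribute to morphisms. This is a form of the quantization theorem \cite{Te}, \cite{HL}, \cite{BFK}.

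\begin{prp}\label{quant}
Let $E_1,E_2\in D^b(\XX)$ lie in the windows centred at $0$ and $\theta$ respectively, or both in the window centred at $-\theta$. Then $\RHom_\XX(E_1,E_2)=\RHom_M(E_1,E_2)$.
\end{prp}

\begin{prf}
The statement is \'etale local on the moduli space of $X_D$, so we may take $X_D$ to be the quotient of a smooth affine variety by a reductive group. The residue is a section of the relative tangent bundle of $\hat X_D$, with zero set $\XX$. It defines a function on the relative cotangent bundle $\mathcal W$. Koszul duality \cite{I}, \cite{Hi} identifies $D^b(\XX)$ with the graded matrix factorizations of this function, compatibly with restriction to open sets.

A critical point is a point $x\in\XX$ together with an infinitesimal automorphism of $x$, nilpotent along $D$. Automorphisms preserve Kempf's optimal destabilizing filtration, so the critical point is $\theta$-semistable in $\mathcal W$ exactly when $x\in M$. We must therefore show that the sheaf of morphisms has no invariant local cohomology along the Kirwan--Ness strata of $\mathcal W$.

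Let $\lambda$ define a stratum, so that $\langle\theta,\lambda\rangle<0$. By the quantization theorem it suffices that the weights of this sheaf, on the centre of the stratum, be less than the weight $\eta'$ of the determinant of the conormal bundle. Here
$$\eta'=(2g-2+n)|\lambda|+n|\lambda|,$$
the two terms coming from $X_D$ and from $T^*\FF$. On the zero section, the factorization of $E_j$ restricts to the direct image of $E_j$ in $\hat X_D$, and by the graded Nakayama lemma this controls the weights on the whole centre. In that presentation each window is an interval of length $\eta'$.

In the first case the weights are thus at most $\eta'+\langle\theta,\lambda\rangle<\eta'$. In the second, there are finitely many strata and $\theta$ is small, so the endpoints of the common interval are not integers. The weights are then at most $\eta'-1$.
\end{prf}

It follows that $P^\vee=P'$ on all of $\XX\times_A\cM$. For by Grothendieck duality $P^\vee$ lies in the window centred at $-\theta$, as does $P'$. Twist the cone of $P'\to P^\vee$ by a vector bundle on $\cM$ and push it down to $\XX$. The result lies in this window and vanishes on $M$, so its identity map is zero.

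\section{Duality for semistable Higgs bundles}

\subsection{Reconstructing the Poincar\'e sheaf}

Define
$$\Pi_X(E)=i_*(\varpi^*E\otimes\OO(-\rho))|_M .$$
By Section \ref{par}, the map $\hat X\cap M\to X$ is smooth and surjective. So $\Pi_X$ is exact and faithful on quasi-coherent sheaves, and it detects coherence. The relative canonical bundle of $\varpi$ and the determinant of the normal bundle of $i$ are both $\OO(-2\rho)$. Hence $\Pi_X$ commutes with duality, and the right adjoint of $i_*(\varpi^*(\cdot)(-\rho))$ is $\varpi_*(i^*(\cdot)(-\rho))$. Here and below we suppress fixed shifts. Applying this adjoint to $P$, we obtain on $X\times\cM$ the complex
$$Q=\varpi_*(i^*P\otimes\OO(-\rho)).$$
Let $\check Q$ be its counterpart on $M\times Y$.

\begin{prp}\label{descent}
There is a maximal Cohen--Macaulay sheaf $\PP$ on $X\times_BY$ with $Q=\Pi_Y\PP$ and $\check Q=\Pi_X\PP$. It satisfies the weight condition for $\TT$ in each variable, and it defines an equivalence over the elliptic locus.
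\end{prp}

\begin{prf}
In its chart, $X$ has codimension $r$ in $T^*L$. By base change and Proposition \ref{stack}(2), the derived fibres of $Q$ in $T^*L$ lie in degrees $[-r,0]$. The acyclicity lemma then shows that $\pr_{X*}(Q\otimes V)$ is a maximal Cohen--Macaulay sheaf for every sufficiently ample vector bundle $V$. So $Q$ is a sheaf, and it is the extension of its restriction to the elliptic locus.

Work now over the elliptic locus of $A$, where $M=\XX$ is smooth. There the extreme degrees in Proposition \ref{stack}(3) give
$$H^1(\ell,P'|_\ell)=0,\qquad H^0(\ell,P'|_\ell(-1))=0.$$
Let $\pi_\alpha$ denote the projection on the side of $\cM$. The first equation, on that side, shows that $\pi_{\alpha*}P'$ is a sheaf, flat over $M$. So $E=\Phi'(\pi_\alpha^*V)$ is a vector bundle for sufficiently ample $V$. By the second equation, its summands on any $\alpha$-line of $M$ have degree at most zero.

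On the generic fibre, $\pi_\alpha$ is the base change of the quotient of $A$ by the reflection in $\alpha$, and $P'$ descends to this quotient. So there $\det E$ is pulled back from the smooth stack with partial flags. Since vertical divisors are principal this holds everywhere, and $E$ has degree zero on the $\alpha$-lines. It is therefore trivial on them.

Now $\OO(-\rho)$ has degree $-1$ on these lines, so $\RHom(E,\Pi_XE')=0$ for all $E'$. The inverse of $\Phi'$ has kernel $P$, so by Theorem \ref{parab} this means that $\pi_{\alpha*}Q=0$. Regarded as a sheaf on $X\times\hat Y_D$, the twist $Q(\rho)$ is thus a pull-back along each of the $\mathbf P^1$-bundles $\pi_\alpha$. Composing the functors $\pi_\alpha^*\pi_{\alpha*}$ along a reduced word for the longest element, we see that it is pulled back from $X\times Y_D$. On its scheme-theoretic support the residues lie in every Borel subalgebra, so they vanish. Hence $Q=\Pi_Y\PP$ over the elliptic locus, for a sheaf $\PP$ on $X\times_BY$.

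Likewise $\check Q=\Pi_X\check\PP$. The first equation says that the transform from $M$ to $\cM$ with kernel $P$ is intertwined, by $\Pi_X$ and $\Pi_Y$, with the transform with kernel $\PP$. The dual of the second says that its inverse is intertwined with the transform with kernel $\check\PP^\vee$. Over the elliptic locus $\Pi_X$ and $\Pi_Y$ are fully faithful on sheaves, so both convolutions of $\PP$ and $\check\PP^\vee$ are the diagonal. Thus $\PP$ defines an equivalence there, and $\check\PP\cong\PP$.

Extend $\PP$ over $B$. Extension commutes with smooth pull-back and with closed embeddings, so $Q=\Pi_Y\PP$ and $\check Q=\Pi_X\PP$ everywhere, and $\PP$ is coherent. On $X\times_A\cM$, duality gives
$$Q^\vee=\varpi_*(i^*P'(-\rho))[\dim\FF].$$
This lies in degrees at most zero. It is the dual of a sheaf, so it is a sheaf. Hence $Q$, and with it $\PP$, is maximal Cohen--Macaulay.

It remains to bound the weights. Let $\lambda$ fix a point of $T^*L$ in the chart of $X$, and let $\eta_L$ be the sum of the positive tangent weights there. Decompose $\FF$ into attracting cells. At a fixed flag, let $-b$ be the sum of the weights normal to its cell. By Proposition \ref{stack}(1), the weights of $P_\FF(-\rho)$ there are at most $\eta_L/2+b+\langle\theta,\lambda\rangle$. Local cohomology along the cell lowers this bound by $b$. The weights of the derived fibre of $Q$ are therefore at most $\eta_L/2+\max\langle\theta,\lambda\rangle$, the maximum being over the fixed flags.

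The condition for $\TT(X)$ is that they be at most $\eta_L/2$ for all $\lambda$. This defines a polytope of characters for a maximal torus of the stabilizer, and only finitely many such polytopes occur. A small neighbourhood of a polytope contains no new lattice points. So for small $\theta$ the condition holds for $Q$, and hence for $\PP$. The other variable is treated by symmetry.
\end{prf}

\subsection{The equivalence}

The Koszul complex of the zero section of $\tilde{\mathfrak g}^n$, twisted by $\OO(-\rho)$, has weights between $\pm n|\lambda|/2$. So if $E\in\TT(X)$, then $i_*(\varpi^*E(-\rho))$ lies in the window centred at $0$. Propositions \ref{stack} and \ref{quant} give, for $V\in D^b(\cM)$,
\begin{equation}\label{adj}
\RHom_M(\Pi_XE,\Phi V)=\RHom_X(E,\pr_{X*}(Q\otimes V)).
\end{equation}
The last direct image lies in $\TT(X)$. So $\Pi_X:\TT(X)\to D^b(M)$ has a right adjoint $R_X$, and $R_X\Phi$ has kernel $Q$. By duality it also has a left adjoint, $L_X(V)=(R_XV^\vee)^\vee$. We can now prove Theorem \ref{main}, by a form of the Barr--Beck argument.

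\begin{prf}
We first establish two isomorphisms,
\begin{equation}\label{squares}
\Pi_X\Psi\cong\Phi\,\Pi_Y,\qquad \Psi R_Y\cong R_X\Phi .
\end{equation}
Let $E\in\TT(Y)$. Since $\Pi_X\PP=\check Q$, adjunction and restriction to $\cM$ give a map
$$\Pi_X\Psi(E)=\pr_{M*}R\mathcal Hom(E^\vee,\check Q)\longrightarrow\pr_{M*}R\mathcal Hom(\Pi_YE^\vee,P)=\Phi(\Pi_YE).$$
After tensoring with a vector bundle on $M$ and taking cohomology, this is (\ref{adj}) for the dual group. So it is an isomorphism. In particular $\Psi(E)$ is bounded and coherent. Its weights occur among those of $\PP$, so it lies in $\TT(X)$.

Next, $\PP$ satisfies the weight condition in the variable $Y$. Testing with vector bundles on $X$, we may therefore apply to it the adjunction between $L_Y$ and $\Pi_Y$:
$$\Psi(R_YV)=\pr_{X*}R\mathcal Hom(L_YV^\vee,\PP)=\pr_{X*}R\mathcal Hom(V^\vee,Q)=R_X\Phi(V).$$
We also need the particular map $\Psi R_Y\to R_X\Phi$ which is adjoint to the first isomorphism in (\ref{squares}) to be invertible. It is so over the elliptic locus, where $\Psi$ is an equivalence. If $V$ is a sufficiently ample vector bundle, both sides are maximal Cohen--Macaulay sheaves in the same degree, so the map is invertible everywhere. Such $V$ generate $D^b(\cM)$.

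Conjugate $\Psi$ and $\Phi$ by duality, so that they commute with the left adjoints instead. Let $\mathcal A_Y\subset\TT(Y)$ be the thick subcategory generated by the image of $L_Y$, and define $\mathcal A_X$ similarly. For $E\in\TT(Y)$ we have
$$\RHom(L_YV,E)=\RHom(\Phi V,\Phi\Pi_YE)=\RHom(\Psi L_YV,\Psi E),$$
and by the previous paragraph this isomorphism is induced by $\Psi$. So $\Psi$ identifies $\mathcal A_Y$ with $\mathcal A_X$, and it identifies the modules over them defined by $E$ and $\Psi E$.

It now suffices to show that $E\mapsto\RHom(\cdot,E)$ is an equivalence
\begin{equation}\label{monad}
\TT(Y)\simeq\{E'\in{\rm Ind}\,\mathcal A_Y:\ \Pi_YE'\in D^b(\cM)\},
\end{equation}
for $\Psi$ matches the right hand side with its counterpart for $X$. Write $|E'|$ for the quasi-coherent complex which is the colimit of an ind-object $E'$.

Given $E\in\TT(Y)$, let $E'\to E$ be the ind-object of $\mathcal A_Y$ defining the same module. Testing against the objects $L_YV$ gives $\Pi_YE'=\Pi_YE$. Since $\Pi_Y$ is exact and faithful, $|E'|=E$. Hence
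$$\RHom(E_1',E_2')=\RHom(E_1',E_2)=\RHom(|E_1'|,E_2)=\RHom(E_1,E_2),$$
and the functor is fully faithful.

Conversely, suppose $\Pi_YE'$ is bounded and coherent. Then so is $E=|E'|$. Derived fibres commute with colimits, so $E$ satisfies the weight condition. The map $E'\to E$ becomes invertible under $\Pi_Y$, and is therefore an isomorphism of $\mathcal A_Y$-modules. This proves (\ref{monad}), and $\Psi$ is an equivalence. It is $B$-linear because $\PP$ lies on $X\times_BY$. On $X_d\times_BY_w$ the sheaf $\PP$ has the central characters $(w,d)$ of $P$, which gives the stated labels.

Finally, let $b\in B$ have smooth cameral curve. The relations (\ref{trans}) extend, by reflexivity, over the elliptic locus of $A$. At $b$, the group $\cJ_b$ acts transitively on each component of $Y_b$. The bundles $P_y$ are algebraically trivial, so they descend from $\hat X_b$ to $X_b$. It follows that $\PP_x$, for $x\in X_b$, is a homogeneous bundle on each component of $Y_b$, once its central character is removed. It is simple because $\PP$ defines an equivalence, and so it is a line bundle in $\Pic^0$. The same holds in the other variable. A line bundle of this kind which defines an equivalence identifies each abelian variety with the dual of the other, and so is a Poincar\'e bundle.
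\end{prf}

\end{document}
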